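# The μ = τ conjecture for matrix singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goryunov conjectured that the Tjurina number of a family of symmetric, square or skew-symmetric matrices equals its singular Milnor number. We determine exactly for which matrix sizes and numbers of parameters this is true. In general it is false for all three types. The proof uses the relative Jacobian module of Fernández de Bobadilla, Nuño-Ballesteros and Peñafort-Sanchis, together with a criterion for that module to be Cohen–Macaulay. The same criterion proves the generalised Mond conjecture, for maps defined on complete intersections, in source dimension three and for corank one maps in every source dimension at least two.

## 1. Introduction

### The problem

Let $V$ be one of the spaces $\mathrm{Sym}_n$, $\mathrm{Sq}_n$, $\mathrm{Sk}_n$ of complex symmetric, square or skew-symmetric $n\times n$ matrices, with $n$ even in the last case. Let $h$ be the determinant in the first two cases and the Pfaffian in the third. Put $\Delta=h^{-1}(0)$. The singular locus $\Sigma$ of $\Delta$ has codimension $c=3,4,6$ in $V$, respectively.

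For a germ $M\colon(\mathbb C^s,0)\to V$, let $\tau(M)$ be its Tjurina number for SL-equivalence. The preimage of $\Delta$ under a generic perturbation of $M$ is homotopy equivalent to a wedge of $(s-1)$-spheres. Their number is the *singular Milnor number* $\mu_\Delta(M)$.

**Conjecture (Goryunov [Go]).** If $s\ge c$ and $\tau(M)<\infty$, then $\tau(M)=\mu_\Delta(M)$.

Goryunov and Mond [GM] proved the equality for $s=c$, and also for $s=c-1$. Goryunov [Go] proved it for all simple matrix singularities and for the families associated with boundary function singularities. The latter include the case conjectured by Damon and Pike [DP]. These are the strongest earlier results I know of.

### Results

Define $n_0$ and $s_0$ by the following table.

| type | $c$ | $n_0$ | $s_0$ |
|---|---|---|---|
| symmetric | 3 | 3 | 4 |
| square | 4 | 2 | 5 |
| skew-symmetric | 6 | 4 | 8 |

**Theorem A.** *Let $M\colon(\mathbb C^s,0)\to V$ satisfy $s\ge c$ and $\tau(M)<\infty$.*

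1. *Always $\tau(M)\ge\mu_\Delta(M)$.*
2. *Equality holds if $s\le s_0$, or if $\operatorname{corank}M(0)\le n_0$.*
3. *If $s=s_0+1$ and $\operatorname{corank}M(0)>n_0$, the inequality is strict.*
4. *For every $n>n_0$ and every $s>s_0$, it is strict for some $M$.*

*Hence the conjecture holds for all $s$-parameter families of size $n$ if and only if $n\le n_0$ or $s\le s_0$.*

The examples in (4) are quasi-homogeneous up to a constant block. Their SL and GL Tjurina numbers therefore agree [Go, §1], so passing to GL-equivalence does not rescue the conjecture.

The method has a second application. Let $f\colon(X,S)\to(\mathbb C^{m+1},0)$ be an $\mathcal A$-finite germ, where $(X,S)$ is an $m$-dimensional isolated complete intersection singularity, possibly smooth. The *generalised Mond conjecture* [FN] asserts that $\operatorname{codim}_{\mathcal A_e}(X,f)\le\mu_I(X,f)$, with equality if the image is weighted homogeneous.

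It was proved for $m=2$ in [FN]. For smooth $X$ it is Mond's conjecture, known for $m\le2$ by work of de Jong–van Straten and Mond (see [FNP]). Rimányi [Ri] recently proved it for corank one monogerms $(\mathbb C^3,0)\to(\mathbb C^4,0)$.

We say that $f$ has corank at most one if its stable unfoldings do.

**Theorem B.** *Suppose that $m=3$, or that $m\ge2$ and $f$ has corank at most one. Let $g$ be a reduced equation of the image of $f$, with Jacobian ideal $J(g)$. Then*
$$\mu_I(X,f)=\operatorname{codim}_{\mathcal A_e}(X,f)+\dim_{\mathbb C}\frac{J(g)+(g)}{J(g)}.$$
*In particular, the generalised Mond conjecture holds in these cases.*

Nothing is claimed for corank at least two when $m\ge4$.

### Method and credit

The key idea comes from [FNP], which builds on [DM]. One compares $\mu$ and $\tau$ through the quotient of the Jacobian ideal of an unfolding by its relative Jacobian ideal. Equality is equivalent to this module being Cohen–Macaulay, and that property can be transferred from one example to other germs.

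We control the property by the projective dimensions of Koszul cycles. The condition used is a truncated form of sliding depth [HVV], or of tameness of divisors (see [Wa]). Lemma 2.1(a) is modelled on the residual intersection theorem of [HVV], and the case $s=c+1$ is close to Pellikaan's work [Pe]. Section 6 combines Saito's residues [Sa] with alternating forms on multiple point spaces, in the spirit of [GM93].

## 2. Koszul cycles

Let $R$ be a regular local ring and $a=(a_1,\dots,a_r)\in R^r$. Let $K^p(a)=\bigwedge^pR^r$ be the Koszul complex with differential $a\wedge$. Write $Z^p(a)$, $B^p(a)$, $H^p(a)$ for its cycles, boundaries and cohomology. We set $\operatorname{pd}0=-\infty$.

Call $a$ **$q$-tame** if
$$\operatorname{pd}_RZ^p(a)\le p-1\qquad(1\le p\le q).$$

**Lemma 2.1.** *Let $2\le s\le r$, $I=(a_1,\dots,a_r)\ne0$ and $J=(a_1,\dots,a_s)$. Suppose that the support of $I/J$ has codimension at least $s$.*

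*(a) If $a$ is $(s-1)$-tame, then $\operatorname{pd}R/J\le s$.*

*(b) If $a$ is $(s-2)$-tame and $\operatorname{pd}R/J\le s$, then $a$ is $(s-1)$-tame.*

*Proof.* For $s\le k\le r$, use a subscript $k$ for the Koszul modules of $(a_1,\dots,a_k)$. Since $J\ne0$, we have $Z^0_k=0$.

We claim that if $k<r$, $1\le p\le s-1$ and $\operatorname{pd}Z^{p-1}_k\le p-2$, then there is an exact sequence
$$0\to Z^{p-1}_k\to Z^p_{k+1}\to Z^p_k\to0.\tag{1}$$

An element $\omega+e_{k+1}\wedge\eta$ is a cycle exactly when $\omega\in Z^p_k$ and $a_{k+1}\omega=(a_1,\dots,a_k)\wedge\eta$. Projection to $\omega$ thus has kernel $Z^{p-1}_k$ and cokernel isomorphic to
$$C=a_{k+1}H^p_k\subset K^p_k/B^p_k.$$
The exact sequence
$$0\to Z^{p-1}_k\to K^{p-1}_k\to K^p_k\to K^p_k/B^p_k\to0$$
gives $\operatorname{pd}K^p_k/B^p_k\le p$. By Auslander–Buchsbaum, every associated prime of $C$ has height at most $p<s$. At a prime of height less than $s$, however, $a_{k+1}$ lies in $J$, and $J$ annihilates $H^p_k$. Hence $C=0$, proving the claim.

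Let $q\le s-1$. By (1) and induction on $p$, if $(a_1,\dots,a_{k+1})$ is $q$-tame, then so is $(a_1,\dots,a_k)$. Part (a) now follows from
$$0\to Z^{s-1}_s\to R^s\to R\to R/J\to0.\tag{2}$$

In (b), all the truncations are $(s-2)$-tame, so (1) is exact for $p=s-1$ and all $k$. By (2), $\operatorname{pd}Z^{s-1}_s\le s-2$. Ascending induction on $k$ in (1) gives $\operatorname{pd}Z^{s-1}_r\le s-2$. ∎

**Lemma 2.2.** *Suppose that $R/I$ is Cohen–Macaulay of codimension $c\ge2$, where $I=(a_1,\dots,a_r)$. Then $a$ is $c$-tame. If also $\operatorname{pd}H^{c+1}(a)\le c$, then $a$ is $(c+1)$-tame.*

*Proof.* Let $F_\bullet$ be the minimal free resolution of $R/I$, of length $c$. Lift the identity of $R$ to a map from the homological Koszul complex to $F_\bullet$. Its cone has homology only in degrees at least $2$, supported on $V(I)$. The dual of the cone therefore has no cohomology below degree $c+2$. So the dual map $F^\bullet\to K^\bullet$ is an isomorphism on cohomology in degrees at most $c$.

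In particular $H^p=0$ for $p<c$. For such $p$, the complex $K^0\to\dots\to K^{p-1}$ resolves $Z^p$.

The map from $F^\bullet$ to $K^0\to\dots\to K^{c-1}\to Z^c$ is a quasi-isomorphism. Its cone gives a resolution
$$0\to F^0\to F^1\oplus K^0\to\dots\to F^c\oplus K^{c-1}\to Z^c\to0.$$
The first map splits, since $F^0\to K^0$ is an isomorphism. Thus $\operatorname{pd}Z^c\le c-1$.

Finally, $B^{c+1}=K^c/Z^c$ has projective dimension at most $c$. The last assertion follows from $0\to B^{c+1}\to Z^{c+1}\to H^{c+1}\to0$. ∎

Call a holomorphic function $q$-tame at a point if its sequence of partial derivatives is $q$-tame there. This is an open condition and does not depend on coordinates. If $\Phi$ is a submersion, then $h\circ\Phi$ is $q$-tame at $x$ if and only if $h$ is $q$-tame at $\Phi(x)$. Indeed, adding a dummy variable replaces $Z^p$ by a flat extension of $Z^p\oplus Z^{p-1}$.

## 3. The Jacobian module of a matrix family

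Let $N=\dim V$, and let $I_h\subset\mathbb C[V]$ be the Jacobian ideal of $h$. The following facts come from the classical resolutions of $I_h$; see [GM, §§2–3].

- $I_h$ is the ideal of $\Sigma$, and $\mathbb C[V]/I_h$ is Cohen–Macaulay of codimension $c$. It is Gorenstein in the skew case.
- The module $\operatorname{Der}(h)$ of vector fields annihilating $h$ is generated by the infinitesimal SL-action. Consequently $\tau(M)=\dim T(M)$, where
$$T(M)=\mathcal O_s^N\big/\big(\langle\partial M/\partial x_1,\dots,\partial M/\partial x_s\rangle+M^*\operatorname{Der}(h)\big).$$

Near a matrix of corank $k>0$, the Schur complement is a submersion $\Phi$ to the space of $k\times k$ matrices of the same type. We have $h=u\cdot(h_k\circ\Phi)$, where $u$ is a unit and $h_k$ is the determinant or Pfaffian of size $k$. Rescaling $\Phi$ absorbs $u$. Thus **tameness of $h$ at a point depends only on the type and the corank**. At corank zero $dh\ne0$, so all the $Z^p$ are free.

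Now let $s\ge c$ and $\tau(M)<\infty$. Put $R=\mathcal O_{\mathbb C^s\times V,0}$ and $\Lambda=\mathcal O_{V,0}$, and define
$$G(x,A)=h(M(x)+A),\qquad I=J(G),\qquad J=\Big(\frac{\partial G}{\partial x_1},\dots,\frac{\partial G}{\partial x_s}\Big),\qquad\mathcal T=I/J.$$
The module $\mathcal T$ is the analogue of $M_y(F)$ in [FNP].

**Proposition 3.1.** *The module $\mathcal T$ is finite over $\Lambda$. It has rank $\mu_\Delta(M)$ and needs exactly $\tau(M)$ generators. Moreover:*

*(a) $\tau(M)\ge\mu_\Delta(M)$, with equality if and only if $\operatorname{pd}_RR/J\le s$.*

*(b) If a nonzero element of $\mathcal T$ is killed by a power of $G$, then $\tau(M)>\mu_\Delta(M)$.*

*Proof.* The map $\Psi(x,A)=M(x)+A$ is a submersion, so $I\cong R^N/\Psi^*\operatorname{Der}(h)$. It follows that the restriction of the sheaf $\mathcal T$ to a fixed value of $A$ is $T(M+A)$. At $A=0$, the preparation theorem and Nakayama's lemma give finiteness and the number of generators.

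For generic small $A$, the map $M+A$ is transverse to the rank strata of $\Delta$. These strata are SL-orbits, so $T(M+A)$ vanishes at the points mapped into $\Delta$. At other points $I$ is the unit ideal, and $T(M+A)$ is the Jacobian algebra of $h\circ(M+A)$.

The rank of $\mathcal T$ is therefore the sum of the Milnor numbers of $h\circ(M+A)$ off its zero level. By the theorem of Lê and Siersma this sum is $\mu_\Delta(M)$; see [Go, §3]. (It agrees with the sum for a generic member of a versal deformation. Indeed, after further parameters are adjoined, the relative critical locus over a transverse member is a finite relative complete intersection, hence flat.)

Thus $\tau\ge\mu_\Delta$, with equality exactly when $\mathcal T$ is free over $\Lambda$. By Auslander–Buchsbaum this means $\operatorname{pd}_R\mathcal T\le s$. Since $\operatorname{pd}R/I\le c\le s$, part (a) follows from
$$0\to\mathcal T\to R/J\to R/I\to0.$$

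The set $\operatorname{Supp}\mathcal T\cap\{G=0\}$ misses the generic fibre. An element as in (b) is therefore $\Lambda$-torsion, and $\mathcal T$ is not free. ∎

This proves Theorem A(1). Finiteness also shows that $\operatorname{Supp}\mathcal T$ has codimension at least $s$. Applying Lemma 2.1 to $dG$ gives the following.

**Corollary 3.2.** *If $h$ is $(s-1)$-tame at $M(0)$, then $\tau(M)=\mu_\Delta(M)$. The converse holds provided $h$ is $(s-2)$-tame at $M(0)$.* ∎

## 4. The cases of equality

Theorem A(2) follows from Corollary 3.2 and the next two propositions.

**Proposition 4.1.** *At a matrix of corank at most $n_0$, the function $h$ is $q$-tame for every $q$.*

*Proof.* It suffices to consider $h_k$ at the origin for $k\le n_0$. Except for $\mathrm{Sym}_3$, this is a coordinate or a nondegenerate quadratic form. The Koszul complex then gives the required resolutions.

For $\mathrm{Sym}_3$, Lemma 2.2 gives $3$-tameness. The inclusion of the trace-zero hyperplane has $s=5$ and $\tau=\mu_\Delta=1$ [Go, §§2–3]. The converse in Corollary 3.2 therefore gives $4$-tameness. For $p\ge5$, the module $Z^p$ is a second syzygy over a regular ring of dimension $6$, so $\operatorname{pd}Z^p\le4\le p-1$. ∎

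**Proposition 4.2.** *For every $n$, the function $h$ is $(s_0-1)$-tame everywhere.*

*Proof.* In the symmetric and square cases $s_0-1=c$, and Lemma 2.2 applies. In the skew case we may assume $n\ge6$. By the same lemma, it suffices to show that $H^7=H^7(dh)$ is Cohen–Macaulay of codimension $6$.

*Step 1: $H^7$ on the smooth locus.* Write $V=\bigwedge^2E$ with $\dim E=n$, and put $l=n-4$. Let $\Sigma^\circ\subset\Sigma$ be the locus of rank exactly $l$. Its complement $\Sigma'$ in $\Sigma$ has codimension $15$ in $V$.

Along $\Sigma^\circ$, the function $h$ is a nondegenerate quadratic form in six normal coordinates. The natural map $H^7\to\Omega^7_V|_\Sigma$ therefore identifies $H^7|_{\Sigma^\circ}$ with $\det(N^*_{\Sigma^\circ/V})\otimes\Omega^1_{\Sigma^\circ}$. Since $\Sigma$ is a Gorenstein cone, this determinant is trivial. So
$$H^7|_{\Sigma^\circ}\cong\Omega^1_{\Sigma^\circ}.$$

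The module $Z^7$ is reflexive and $\operatorname{pd}B^7\le6$. Hence $H^7$ has depth at least $2$ along $\Sigma'$, and it equals the direct image of its restriction to $\Sigma^\circ$. The same holds for any maximal Cohen–Macaulay module on $\Sigma$. It is thus enough to find a maximal Cohen–Macaulay extension of $\Omega^1_{\Sigma^\circ}$.

*Step 2: a candidate.* On the Grassmannian $\mathrm{Gr}(l,E)$, let $0\to U\to E\to Q\to0$ be the tautological sequence, so that $Q$ has rank $4$. Let $Y$ be the total space of $\bigwedge^2U$. The natural map $\pi\colon Y\to\Sigma$ is proper and is an isomorphism over $\Sigma^\circ$. On $Y$ define a vector bundle $\mathcal K$ by
$$0\to\mathcal K\to{\textstyle\bigwedge^2}E\otimes\mathcal O_Y\to{\textstyle\bigwedge^2}Q\to0.\tag{3}$$
Over $\Sigma^\circ$ it is the tangent bundle. By Grothendieck duality, $\pi_*\mathcal K^*$ is maximal Cohen–Macaulay provided that
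$$H^i(Y,\mathcal K^*)=H^i(Y,\mathcal K\otimes\omega_Y)=0\qquad(i>0).\tag{4}$$

*Step 3: the vanishing.* We have $\omega_Y\cong(\det U^*)^{-n+l-1}=(\det U^*)^{-5}$. The direct image of $\mathcal O_Y$ on the Grassmannian is $\bigoplus_\nu S_\nu U^*$, where
$$\nu_1=\nu_2\ge\nu_3=\nu_4\ge\dots\ge\nu_{l-1}=\nu_l\ge0.$$

We use Bott's theorem [We, §4.1] in the following form. Attach to $S_\alpha U^*\otimes S_\beta Q^*$ the sequence $w=(\alpha,\beta)+(n-1,\dots,0)$. If $w$ has a repeated entry, all cohomology vanishes. If $w$ is strictly decreasing, higher cohomology vanishes and $H^0$ is an irreducible $\mathrm{GL}(E)$-module.

For $\mathcal O_Y$ and $\bigwedge^2Q^*$, the last four entries of $w$ are $(3,2,1,0)$ and $(4,3,1,0)$, respectively. The other entries are at least $4$. Neither bundle has higher cohomology, and the dual of (3) gives the first half of (4).

For $\omega_Y$ and $\bigwedge^2Q\otimes\omega_Y$, the last six entries are, respectively,
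$$(\nu_l,\nu_l-1,3,2,1,0)\qquad\text{and}\qquad(\nu_l,\nu_l-1,3,2,0,-1).$$
In both cases $w$ has a repetition if $\nu_l\le4$ and is strictly decreasing if $\nu_l\ge5$. Again there is no higher cohomology.

For $\nu_l\ge5$, put $\alpha=\nu-(5,\dots,5)$. The equivariant map
$${\textstyle\bigwedge^2}E\otimes H^0(S_\alpha U^*)\to H^0(S_\alpha U^*\otimes{\textstyle\bigwedge^2}Q)$$
is nonzero and has irreducible target, so it is surjective. Tensoring (3) with $\omega_Y$ now gives the second half of (4). ∎

## 5. The counterexamples

Until §5.4, let $V$ be $\mathrm{Sym}_4$, $\mathrm{Sq}_3$ or $\mathrm{Sk}_6$. Put $d=\deg h$, so $d=4,3,3$, respectively.

Let $M$ be the inclusion of a generic $s$-dimensional linear subspace $L\subset V$. By Bertini's theorem, $M$ is transverse to the rank strata away from $0$. By Euler's identity, $h|_L$ has no critical point off its zero level. Hence $\tau(M)<\infty$.

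Let $J_L\subset I_h$ be generated by the derivatives of $h$ in the directions of $L$. In the coordinates $(x,X)$ with $X=x+A$, the module $\mathcal T$ is obtained from the graded module $I_h/J_L$ by flat extension.

Put $X^\sharp=h(X)X^{-1}$. This is a polynomial map $V\to V$ of degree $d-1$ whose entries generate $I_h$, and
$$(X^\sharp)^\sharp=\pm h(X)^{d-2}X.\tag{5}$$
The derivative $dh_X(v)$ is a fixed nonzero multiple of $\operatorname{tr}(X^\sharp v)$. Let $L^\perp$ be the orthogonal of $L$ for the trace form. Inversion is an automorphism of $V\setminus\Delta$, so on this open set $J_L$ is the reduced ideal of the smooth variety
$$P=\{X\notin\Delta:X^{-1}\in L^\perp\}=\{Y^\sharp:Y\in L^\perp\setminus\Delta\}.$$

### 5.1 Three examples with torsion

**Lemma 5.1.** *For $(V,s)=(\mathrm{Sym}_4,5)$, $(\mathrm{Sq}_3,6)$ and $(\mathrm{Sk}_6,10)$, there is a homogeneous $\varphi\in I_h\setminus J_L$ with $h^k\varphi\in J_L$ for some $k$. Hence $\tau(M)>\mu_\Delta(M)$.*

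*Proof.* Let $W_j\subset\mathbb C[L^\perp]$ be spanned by the products of one linear form and $j$ entries of $Y^\sharp$. By (5), the substitution $X=Y^\sharp$ defines a linear map
$$(I_h/J_L)_{d-1+j}\to h^{d-2}W_j.$$
An element of its kernel vanishes on $P$, so it is killed by a power of $h$. It therefore suffices to verify the following table, where each row shows that the source has larger dimension than the target.

| $V$ | $s$ | $j$ | $\dim(I_h)_{d-1+j}$ | $\dim(J_L)_{d-1+j}$ | $\dim W_j$ |
|---|---|---|---|---|---|
| $\mathrm{Sym}_4$ | 5 | 2 | $10\cdot55-15\cdot10+6=406$ | $\le5\cdot55=275$ | $\le130$ |
| $\mathrm{Sq}_3$ | 6 | 1 | $9\cdot9-16=65$ | $\le6\cdot9=54$ | $\le10$ |
| $\mathrm{Sk}_6$ | 10 | 1 | $15\cdot15-35=190$ | $\le10\cdot15=150$ | $\le35$ |

The dimensions of $I_h$ come from the resolutions in [GM, §3]. For $\mathrm{Sym}_4$ there are $10$ cubic generators, $15$ linear syzygies and $6$ linear second syzygies. For $\mathrm{Sq}_3$ there are $9$ quadrics with $16$ linear syzygies. For $\mathrm{Sk}_6$ there are $15$ quadrics with $35$ linear syzygies.

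In the last two rows, $W_1$ consists of cubics in $3$ and $5$ variables, respectively. This gives the bounds $10$ and $35$.

In the first row, the entries of $Y^\sharp$ cut out a curve $C\subset\mathbb P(L^\perp)=\mathbb P^4$. It is smooth by Bertini, since the rank one locus has codimension $6$. The resolution gives its Hilbert series as $(1+3t+6t^2)/(1-t)^2$. So $C$ has degree $10$ and genus $6$, and its conormal bundle has rank $3$ and degree $-60$.

We have $W_2\subset H^0(\mathcal I_C^2(7))$. By Riemann–Roch,
$$\chi(\mathcal I_C^2(7))=\binom{11}{4}-\chi(\mathcal O_C(7))-\chi(N_C^*(7))=330-65-135=130.$$
On the blow-up of $\mathbb P^4$ along $C$, let $\ell$ be the hyperplane class and $e$ the exceptional divisor. The class $3\ell-e$ is globally generated. It is big, because $Y\mapsto Y^\sharp$ is birational from $\mathbb P^4$ onto its image. The canonical class is $K=-5\ell+2e$, so
$$7\ell-2e=K+4(3\ell-e).$$
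Kawamata–Viehweg vanishing gives $\dim H^0(\mathcal I_C^2(7))=130$.

The last assertion of the lemma is Proposition 3.1(b). ∎

### 5.2 Skew-symmetric matrices with nine parameters

**Lemma 5.2.** *For $(V,s)=(\mathrm{Sk}_6,9)$, we have $\tau(M)\ge37$ and $\mu_\Delta(M)\le32$.*

*Proof.* Let $\bar I$ and $\bar J$ be the images of $I_h$ and $J_L$ in $\mathbb C[L]$. Then $\tau(M)\ge\dim\bar I/\bar J$.

The ring $\mathbb C[L]/\bar I$ is a generic linear section of the Cohen–Macaulay cone over $\mathrm{Gr}(2,6)$. Its Hilbert series is $(1+6t+6t^2+t^3)/(1-t)^3$. So $\bar I$ has dimensions $15,100,381$ in degrees $2,3,4$.

The ideal $\bar J$ is generated by nine quadrics in nine variables. Taking the Koszul relations into account, its dimensions in those degrees are at most $9$, $81$ and $9\cdot45-\binom92=369$. Hence
$$\tau(M)\ge6+19+12=37.$$

For generic $A$, the critical scheme of $h$ on $(A+L)\setminus\Delta$ is the transverse intersection $P\cap(A+L)$. The map $Y\mapsto Y^\sharp$ is a double cover $L^\perp\setminus\Delta\to P$. Each critical point thus gives two isolated solutions $Y\in L^\perp$ of $Y^\sharp\equiv A\pmod L$. These are six quadratic equations in six unknowns. Bézout's theorem gives $2\mu_\Delta(M)\le2^6$. ∎

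*Remark.* The example $(\mathrm{Sq}_3,6)$ can also be checked this way. The module $T(M)$ has three generators and $16$ linear relations in six variables, so $\tau\ge3+(18-16)=5$. Bézout gives $\mu_\Delta\le2^3/2=4$.

### 5.3 More parameters

Take $L$ and $\varphi$ from Lemma 5.1. For $t\ge1$ define
$$M'(x,z)=x+q(z),\qquad(x,z)\in L\times\mathbb C^t,$$
where $q\colon\mathbb C^t\to V$ is a generic homogeneous quadratic map. This germ is quasi-homogeneous, with weights $2$ for $x$ and $1$ for $z$.

It is transverse to the rank strata off the origin. For $z=0$ this follows from the choice of $L$, and for $z\ne0$ from parametric transversality in $q$. As before, Euler's identity then gives $\tau(M')<\infty$.

Use the coordinates $(x,z,X)$ with $X=x+q(z)+A$. The ideals attached to $M'$ satisfy
$$I=I_hR,\qquad J_LR\subset J\subset J_LR+(z).$$
So $\varphi$ is killed by a power of $G=h(X)$ in $I/J$. Setting $z=0$ shows that $\varphi\notin J$. By Proposition 3.1(b), $\tau(M')>\mu_\Delta(M')$.

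### 5.4 End of the proof of Theorem A

Sections 5.1–5.3 give counterexamples for every $s>s_0$ in the smallest admissible size $n_1>n_0$, namely $n_1=4,3,6$. Adding a constant invertible block changes neither $\tau$ nor $\mu_\Delta$, by the Schur complement description in §3. This proves (4).

For (3), let $s=s_0+1$. By Proposition 4.2, $h$ is $(s-2)$-tame everywhere. Corollary 3.2 therefore gives
$$\tau(M)=\mu_\Delta(M)\iff h\text{ is }s_0\text{-tame at }M(0).$$
The examples $(\mathrm{Sym}_4,5)$, $(\mathrm{Sq}_3,6)$ and $(\mathrm{Sk}_6,9)$ show that $h$ is not $s_0$-tame at corank $n_1$. Tameness is open, and every matrix of larger corank is a limit of matrices of corank $n_1$. So $h$ is not $s_0$-tame at any matrix of corank greater than $n_0$. This proves (3). ∎

## 6. Maps on complete intersections

For a reduced hypersurface $D=\{g=0\}$ in a manifold, $\Omega^p(\log D)$ is the sheaf of meromorphic $p$-forms $\omega$ such that $g\omega$ and $dg\wedge\omega$ are holomorphic [Sa]. Its sections extend across analytic subsets of codimension at least two.

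We will deduce Theorem B from Lemma 2.1 and the following result.

**Theorem 6.1.** *Let $F\colon(\mathbb C^e,S)\to(\mathbb C^{e+1},0)$ be a stable multigerm with image $D$. Then $\operatorname{pd}\Omega^p(\log D)\le p$ for $p\le2$. If $F$ has corank at most one, this holds for all $p$.*

### 6.1 Residues

Let $\varepsilon\colon Z'\to Z$ be a finite map, with $Z$ smooth and $Z'$ normal of pure dimension $\dim Z-1$. Call $\varepsilon$ *ordinary* if there is an analytic set $W\subset Z$ of codimension at least $3$ with the following property. Over $Z\setminus W$, the space $Z'$ is smooth and $\varepsilon$ is an immersion whose only multiple points are transverse double points.

Stable maps in these dimensions are ordinary, since triple points and non-immersive points have codimension $3$ in the target.

**Lemma 6.2.** *Let $\varepsilon$ be ordinary, with image $D$.*

*(a) The residue gives an exact sequence*
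$$0\to\Omega^1_Z\to\Omega^1_Z(\log D)\to\varepsilon_*\mathcal O_{Z'}\to0.$$

*(b) Suppose $Z'$ is smooth. Let $D'\subset Z'$ be the closure of the set of double points over $Z\setminus W$. Then the residue gives an exact sequence*
$$0\to\Omega^p_Z\to\Omega^p_Z(\log D)\xrightarrow{\ \mathrm{res}\ }\varepsilon_*\Omega^{p-1}_{Z'}(\log D').$$
*The image consists of the forms whose residues along $D'$ are opposite on the two sheets over a general double point.*

*Proof.* First work over $Z\setminus W$. The assertions are immediate at smooth points of $D$. At a double point, write $D=\{xy=0\}$. A pair of logarithmic forms on the two branches with opposite residues is
$$\Big(\frac{dy}{y}\wedge\alpha+\eta_1,\ -\frac{dx}{x}\wedge\alpha+\eta_2\Big),$$
where $\alpha,\eta_1,\eta_2$ are holomorphic and $\alpha=0$ if $p=1$. This pair is the residue of
$$\frac{dx}{x}\wedge\frac{dy}{y}\wedge\alpha+\frac{dx}{x}\wedge\eta_1+\frac{dy}{y}\wedge\eta_2.$$
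Every logarithmic form has this shape, and those with zero residue are holomorphic. This proves both statements off $W$.

Sections of all the sheaves involved extend uniquely across $W$, because $\varepsilon^{-1}(W)$ has codimension at least $2$ in $Z'$. For a Stein open set $B\subset Z$, Scheja's theorem [Sch] gives $H^1(B\setminus W,\Omega^p_Z)=0$, since $\operatorname{codim}W\ge3$. Taking sections over $B\setminus W$ therefore preserves the short exact sequences just established. ∎

### 6.2 Proof of Theorem 6.1

Choose a finite stable representative $F\colon Y_1\to Y_0$. For $k\ge2$, let $Y_k\subset Y_1^k$ be the closure of the set of $k$-tuples of distinct points with the same image. The symmetric group $\mathfrak S_k$ acts on $Y_k$. Let $\varepsilon_k\colon Y_{k+1}\to Y_k$ forget the last point, with $\varepsilon_0=F$, and let $D_k$ be its image. All modules below are stalks at $0$ of direct images on $Y_0$, and projective dimensions are over $\mathcal O_{Y_0,0}$.

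**Corank at most one.** We use the following facts from [MM]; see also [PZ, §3]. Each $Y_k$ is empty or smooth of dimension $e+1-k$. Each $\varepsilon_k$ is finite and stable. Its double point space is $Y_{k+2}$, with the two sheets exchanged by the transposition $(k+1,k+2)$.

Lemma 6.2 thus gives $\mathfrak S_k$-equivariant maps
$$\mathrm{res}\colon\Omega^p_{Y_k}(\log D_k)\to\Omega^{p-1}_{Y_{k+1}}(\log D_{k+1}).$$
Let $A^p_k$ consist of the $\eta\in\Omega^p_{Y_k}(\log D_k)$ such that $\eta$ is $\mathfrak S_k$-alternating and $\operatorname{res}\eta$ is $\mathfrak S_{k+1}$-alternating. Then $A^p_0=\Omega^p(\log D)$. Put $A^{-1}_k=0$. We claim that
$$0\to(\Omega^p_{Y_k})^{\mathrm{alt}}\to A^p_k\xrightarrow{\ \mathrm{res}\ }A^{p-1}_{k+1}\to0\tag{6}$$
is exact.

If $\eta\in A^p_k$, then $\operatorname{res}\operatorname{res}\eta$ is $\mathfrak S_{k+1}$-alternating by equivariance. It changes sign under $(k+1,k+2)$ by Lemma 6.2(b). Hence it is $\mathfrak S_{k+2}$-alternating, and $\operatorname{res}\eta\in A^{p-1}_{k+1}$.

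Conversely, by Lemma 6.2(b), an element of $A^{p-1}_{k+1}$ is the residue of some logarithmic form on $Y_k$. Antisymmetrising that form over $\mathfrak S_k$ does not change its residue. This gives surjectivity. The kernel is identified by the same lemma.

The first term of (6) is a direct summand of a Cohen–Macaulay module of codimension $k$, so it has projective dimension at most $k$. Induction on $p$ gives $\operatorname{pd}A^p_k\le p+k$. Now take $k=0$.

**Arbitrary corank.** The double point space $Y_2$ of a stable map is empty or Cohen–Macaulay of dimension $e-1$ [NP]. The points of corank at least two have codimension at least $6$ in $Y_1$. Away from their images, the corank one description applies. It follows that $Y_2$ is smooth in codimension one, hence normal, and that $\varepsilon_0$ and $\varepsilon_1$ are ordinary.

Lemma 6.2(a) for $\varepsilon_0$ gives $\operatorname{pd}\Omega^1(\log D)\le1$.

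Let $A\subset\Omega^1_{Y_1}(\log D_1)$ consist of the forms with alternating residue on $Y_2$. Lemma 6.2(b) for $\varepsilon_0$ and Lemma 6.2(a) for $\varepsilon_1$ give
$$0\to\Omega^2_{Y_0}\to\Omega^2(\log D)\to A\to0,\qquad0\to\Omega^1_{Y_1}\to A\to\mathcal O_{Y_2}^{\mathrm{alt}}\to0.$$
The modules $\Omega^2_{Y_0}$, $\Omega^1_{Y_1}$ and $\mathcal O_{Y_2}^{\mathrm{alt}}$ have projective dimension at most $0$, $1$ and $2$. Hence $\operatorname{pd}\Omega^2(\log D)\le2$. ∎

### 6.3 Proof of Theorem B

Choose a stable unfolding $F$ of $(X,f)$, with smooth source and with target coordinates $(y,u)\in\mathbb C^{m+1}\times\mathbb C^r$. Choose a reduced equation $G$ of its image $D$ with $G(y,0)=g$ and $G\in J(G)$. The last condition is achieved by adding a trivial parameter $t$ and multiplying the equation by $\exp t$. Put
$$R=\mathcal O_{m+1+r},\qquad\mathcal T=J(G)/J_y(G),$$
where $J_y(G)$ is generated by the $m+1$ derivatives in $y$. We use two known facts.

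**(i)** The module $\mathcal T$ is finite over $\mathcal O_r$, has rank $\mu_I(X,f)$, and satisfies
$$\dim\mathcal T/\mathfrak m_r\mathcal T=\operatorname{codim}_{\mathcal A_e}(X,f)+\dim\frac{J(g)+(g)}{J(g)}.$$
This is [FN, §§4–6], which extends [FNP] to singular $X$. The rank statement uses that a generic perturbation has only stable, weighted homogeneous singularities. That holds for $m=3$ and in corank one.

**(ii)** We have $\operatorname{pd}_RR/J(G)\le3$. Indeed, let $\mathscr C\subset R$ be the preimage of the conductor of $F$. By [FNP, §3], $R/\mathscr C$ is zero or Cohen–Macaulay of codimension $2$. Since $F$ is stable and $G\in J(G)$, the same section identifies $\mathscr C/J(G)$ with the ring of the ramification locus of $F$. That ring is zero or Cohen–Macaulay of codimension $3$ over $R$.

Choose a vector field $\xi$ with $\xi(G)=G$. The operators $\theta=(dG/G)\wedge$ and $\iota_\xi$ preserve logarithmic forms, and $\theta\iota_\xi+\iota_\xi\theta=1$. Division by $G$ identifies $Z^p(dG)$ with the kernel of $\theta$ on $\Omega^p(\log D)$. The map $\iota_\xi$ embeds this kernel as a direct summand of $\Omega^{p-1}(\log D)$, with retraction $\theta$. By Theorem 6.1,
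$$\operatorname{pd}Z^p(dG)\le p-1\qquad(1\le p\le m)$$
under either hypothesis of Theorem B.

By (i), the support of $\mathcal T$ has codimension at least $m+1$. Lemma 2.1(a), with $s=m+1$, gives $\operatorname{pd}R/J_y(G)\le m+1$. Together with (ii), this gives $\operatorname{pd}_R\mathcal T\le m+1$.

Thus $\mathcal T$ is zero or has depth at least $r$, so it is free over $\mathcal O_r$. Its rank equals the dimension of its special fibre, which by (i) is the stated formula. If the image of $f$ is weighted homogeneous, then $g\in J(g)$ and the correction term vanishes. ∎
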